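\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\TT}{\mathcal T}
\newcommand{\EE}{\mathcal E}
\newcommand{\UU}{\mathsf U}
\newcommand{\ep}{\varepsilon}
\newcommand{\h}{\hbar}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Newt}{Newt}

\begin{document}

\title[Birational Poisson Maps and Quantum Cluster Algebras]{Quantization of Birational Poisson Maps and Quantum Cluster Algebras}
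\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantum tori, birational symplectomorphisms, quantum cluster algebras, roots of unity, minimal model program}

\begin{abstract}
We prove that every birational Poisson map between tori with integral log-canonical brackets has a canonical quantization. It is an isomorphism between the skew fields of fractions of the corresponding quantum tori, it is rational in $q^{1/2}$, and it respects composition. This proves in all dimensions a conjecture of Kontsevich, with automorphisms in place of outer automorphisms. We deduce that an upper quantum cluster algebra with nondegenerate commutation matrix depends only on the underlying Poisson algebra and not on its cluster structure, both for generic $q$ and at roots of unity. Earlier quantizations were built from factorizations into mutations. We show instead that a quantization stays flat along the flips of a minimal model program.
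\end{abstract}
\maketitle

\section{Introduction}

\subsection{Classical, quantum and root of unity cluster algebras}
A compatible pair $(\Lambda,\widetilde B)$ gives rise to three algebras: an upper cluster algebra $\UU$ with a Poisson bracket \cite{BFZ,GSV}, its quantization $\UU_q$ \cite{BZ}, and a root of unity version $\UU_\ep$ \cite{NTY}. Huang, L\^e and Yakimov \cite{HLY} proved that $\UU_\ep$ is a maximal order, and a Cayley--Hamilton algebra over a central copy of $\UU$. This has led to results on Azumaya loci \cite{MNTY} and on automorphisms \cite{WY}. They also pointed out how few general results carry properties from one of the three algebras to another.

All three algebras are glued from tori, and what links them is a property of the gluing maps. A mutation has a quantization, and at an $\ell$-th root of unity the quantization acts on $\ell$-th powers as the classical mutation \cite{BZ,FG,NTY}. But the Poisson algebra $\UU$ does not come with a preferred cluster structure. It may have automorphisms and log-canonical coordinates that are not reached by mutations of the given seed. One would like to know whether these can be quantized too, and so whether $\UU_q$ and $\UU_\ep$ are invariants of the Poisson algebra.

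\subsection{From mutations to all birational Poisson maps}
Kontsevich \cite{Ko2} conjectured that quantizability has nothing to do with mutations. He predicted a homomorphism from the group of \emph{all} birational symplectomorphisms of a torus to the group of outer automorphisms of the skew field of the quantum torus, whose semiclassical limit is the identity.

In dimension two, Blanc \cite{Bl} proved that this group is generated by monomial maps, translations and one mutation, so each of its elements has a quantization. In higher dimensions we know of no set of generators, and of no general result beyond compositions of mutations. Formal quantizations in $\h=\log q$ are governed by period maps \cite{De,BK}, but a formal isomorphism has no reason to preserve the rational skew field. In this paper we prove the conjecture without factoring the map into mutations. As is usual for quantum cluster algebras, we adjoin $q^{1/2}$.

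\subsection{Statements of main results}
Let $\kk$ be a field of characteristic $0$, $M$ a lattice, and $\Lambda:M\times M\to\Z$ a skew-symmetric form. Let $K(\Lambda)$ be the field $\kk(M)$ with the bracket
\[
\{X^m,X^n\}=\Lambda(m,n)X^{m+n}.
\]
Let $\TT_q(\Lambda)$ be the quantum torus over $\kk[q^{\pm1/2}]$, with basis $x^m$ and product
\[
x^mx^n=q^{\Lambda(m,n)/2}x^{m+n},
\]
and let $\FF_q(\Lambda)$ be its skew field of fractions. The $(q^{1/2}-1)$-adic valuation of $\FF_q(\Lambda)$ has residue field $K(\Lambda)$. An isomorphism of such skew fields has \emph{semiclassical limit} $\varphi$ if it preserves these valuations and induces $\varphi$ on the residue fields.

\begin{thmA}
To every Poisson $\kk$-isomorphism $\varphi:K(\Lambda')\to K(\Lambda)$ one can assign a $\kk(q^{1/2})$-isomorphism $\varphi_q:\FF_q(\Lambda')\to\FF_q(\Lambda)$ so that the following hold:
\begin{enumerate}
\item The semiclassical limit of $\varphi_q$ is $\varphi$.
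\item $(\varphi\circ\psi)_q=\varphi_q\circ\psi_q$.
\item Monomial maps and torus translations go to the maps given by the same formulas, and mutations go to quantum mutations.
\end{enumerate}
In particular, the group of birational Poisson automorphisms of the torus acts faithfully on $\FF_q(\Lambda)$.
\end{thmA}

Now let $(\Lambda,\widetilde B)$ be a compatible pair over $\Z$ with $\Lambda$ nondegenerate, as is the case for principal coefficients. Any subset of the frozen variables may be inverted. We take $\UU$ and $\UU_\ep$ over $\C$, and $\UU_q$ over $\C(q^{1/2})$. Primes refer to a second such pair. We assume neither finite generation nor equality with the ordinary cluster algebra.

\begin{thmB}
For every Poisson isomorphism $\varphi:\UU'\to\UU$, the map $\varphi_q$ restricts to an isomorphism $\UU'_q\to\UU_q$. In particular, the group of Poisson automorphisms of $\UU$ embeds in the automorphism group of $\UU_q$.
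\end{thmB}

Let $\ep^{1/2}$ be a primitive $\ell$-th root of unity. Assume condition (Coprime) of \cite{HLY}: $\ell$ is odd and coprime to the skew-symmetrizing integers. Then $\UU$ is identified with a central subalgebra of $\UU_\ep$ by $X^m\mapsto x^{\ell m}$. A \emph{Laurent chart} of $\UU$ is a transcendence basis $X'_1,\dots,X'_N\in\UU$ with integral log-canonical brackets such that $\UU\subseteq\C[X_1'^{\pm1},\dots,X_N'^{\pm1}]$. It need not be a cluster.

\begin{thmC}
\hfill
\begin{enumerate}
\item The quantizations $x'_i$ of the members of any Laurent chart lie in $\UU_q$ and specialize to elements of $\UU_\ep$. There, $x_i'^{\,\ell}$ is a nonzero scalar multiple of $X'_i$, and $\UU_\ep[X_1'^{-1},\dots,X_N'^{-1}]$ is the quantum torus generated by the $x_i'^{\pm1}$.
\item If (Coprime) holds for both pairs, then for every Poisson isomorphism $\varphi:\UU'\to\UU$, the map $\varphi_q$ specializes to an isomorphism $\UU'_\ep\to\UU_\ep$.
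\end{enumerate}
\end{thmC}

To prove Theorem A, we quantize explicitly a blowup of a toric variety on which all divisors of the second torus appear. Flips and a contraction lead from it to a toric variety for the second torus. The key point is that the quantization stays flat under each flip: the obstruction is a local cohomology class which vanishes because the base of the flip is Cohen--Macaulay. The new coordinates then lift to ratios of quantum Laurent polynomials. Finally, a monodromy computation shows that the construction is symmetric in the two tori, which gives part (2).

Several ideas come from earlier work. The blowup models are those of Gross, Hacking and Keel \cite{GHK}, and quantum blowups of surfaces are due to Van den Bergh \cite{VdB}. The use of a compactification to make a formal quantization algebraic goes back to \cite{Ko1}. Deformations and quantizations were compared across flops of symplectic varieties in \cite{Na2,BPW}. The monodromy invariant is a variant of Deligne's construction in \cite{De}. Theorem C uses the trace of \cite{HLY} in an essential way.

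Sect.~2 sets up the framework and states a precise form of Theorem A. Sect.~3 introduces flatness and Sect.~4 proves that it survives flips. Sect.~5 quantizes a chart, and Sect.~6 completes the proof of Theorem A. Theorems B and C are proved in Sect.~7.

\medskip\noindent
{\bf Notation:} The base field is $\C$, except in Sect.~\ref{proofA}. A \emph{divisor} of a function field is a normalized divisorial valuation $\nu$, with valuation ring $\OO_\nu$. Points of varieties are scheme points. We use the terminology of \cite{KM}.

\section{Preliminaries on charts, divisors and mutations}

\subsection{Charts and quantum charts}
Let $K=K(\Lambda)$ with $\Lambda$ nondegenerate of rank $N$. Denote by $\Omega$ the symplectic form inverse to the bracket, and put $\omega=\Omega^{N/2}$. The latter is a constant multiple of $\dlog X_1\wedge\dots\wedge\dlog X_N$. A \emph{chart} $X'$ of $K$ is a Poisson isomorphism $K(\Lambda')\to K$. We write $X'^m$, $m\in M'$, for the images of the monomials, and $T'$ for the torus $\operatorname{Spec}\C[M']$. The given chart is $X$, with torus $T$.

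Let $K_\h$ be $K[[\h]]$ with the Moyal product in the coordinates $\log X_i$, and put $q=e^\h$. We write $x^m$ for $X^m$ viewed in $K_\h$. This embeds $\FF_q(\Lambda)$ in the skew field $K_\h[\h^{-1}]$. A \emph{quantum chart} $x'$ lifting $X'$ is a family of lifts $x'^m\in K_\h$ of the $X'^m$ with
\[
x'^mx'^n=q^{\Lambda'(m,n)/2}x'^{m+n}.
\]
At each order in $\h$, the quotient $x'^m/X'^m$ is polynomial in $m$. Hence $X'^m\mapsto x'^m$ extends, as a series of differential operators, to an isomorphism from the Moyal algebra of $X'$ onto $K_\h$. So every construction made with $x$ can be made with $x'$. Let $\FF_q(x')$ be the skew field generated by $x'$ over $\C(q^{1/2})$.

\subsection{Mutations}
For a primitive $v\in M^*$, let $c\in M$ be the primitive vector such that $\Lambda(c,\cdot)=dv$ with $d>0$. Put $y=X^c$, and choose a monomial $t=X^m$ with $\langle v,m\rangle=1$. For $a\in\C^\times$ put $u=1-y/a$. The \emph{mutation} at $(v,a)$ is $X^m\mapsto X^mu^{-\langle v,m\rangle}$. The \emph{quantum mutation} $\mu$ fixes $x^m$ for $m\in v^\perp$ and satisfies
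\[
\mu(t)=t\,(1-q^{d/2}y/a)^{-1}.
\]
Formally, $\mu$ is conjugation by the quantum dilogarithm $e^{G/\h}$, where
\begin{equation}\label{G}
G=\frac{-\h}{2\sinh(d\h\, y\partial_y/2)}\log u\ \in\ d^{-1}\mathrm{Li}_2(y/a)+\h^2\,\C(y)[[\h^2]].
\end{equation}

\subsection{Toric and symplectic divisors}
Call a divisor of $K$ \emph{toric} if $\omega$ has a pole along it, and \emph{symplectic} if $\Omega$ is regular and nondegenerate along it. These notions do not depend on a chart. For $j\geq0$, let $E(v,a,j)$ be the divisor $\{y=a\}$ in the torus of the chart obtained by mutating $j$ times at $(v,a)$. It is the monomial valuation with $\nu(t)=j$ and $\nu(u)=1$.

\begin{lemma}\label{divisors}
The poles of $\omega$ are simple, and the toric divisors are the monomial valuations $D_v$ for primitive $v\in M^*$. The symplectic divisors are the prime divisors of $T$ and the $E(v,a,j)$ with $j\geq1$.
\end{lemma}
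\begin{proof}
Let $z_1,\dots,z_N$ be local coordinates such that $z_1,\dots,z_r$ cut out the center of $\nu$. The form $\dlog z_1\wedge\dots\wedge\dlog z_r\wedge dz_{r+1}\wedge\dots\wedge dz_N$ has at most a simple pole along $\nu$, and it has a pole exactly when $\nu$ is monomial in $z_1,\dots,z_r$; see \cite[Sect.~2.3]{KM}. Applied on a smooth toric compactification, this gives the first claim.

Let $\nu$ be symplectic. If it has a center on $T$, it is a prime divisor of $T$, since $\omega$ vanishes along exceptional divisors. Otherwise $\nu(X^m)=j\langle v,m\rangle$ with $v$ primitive and $j\geq 1$. Its center on $T\cup D_v$ is then cut out by $z_1=t,z_2,\dots,z_r$ with $r\geq2$. Since $\omega$ has order $0$ along $\nu$, the fact above gives $r=2$ and $\nu(z_2)=1$, and shows that $\nu$ is monomial. The residue of $\Omega$ along $\nu$ is a nonzero multiple of the restriction of $\dlog y$. It vanishes, so $y$ equals a constant $a$ on the center, and $\nu=E(v,a,j)$. The converse is clear.
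\end{proof}

\subsection{Canonical lifts}
A \emph{lift} of $\OO_\nu$ is a closed $\C[[\h]]$-subalgebra $A\subset K_\h$ with $A\cap\h K_\h=\h A$ and $A/\h A=\OO_\nu$. An element of $A$ is invertible if its reduction is. Hence
\begin{itemize}
\item[($*$)] two lifts are equal if they share elements whose reductions generate $\OO_\nu$ up to localization.
\end{itemize}
Define the \emph{canonical lifts}
\[
A_\nu(x)=\begin{cases}
\OO_\nu[[\h]], &\text{if $\nu$ is toric or a prime divisor of $T$},\\
\mu^j\big(\OO_{E(v,a,0)}[[\h]]\big), &\text{if }\nu=E(v,a,j).
\end{cases}
\]
For toric $\nu$ let $I_\nu(x)=\mathfrak m_\nu[[\h]]$. This ideal of $A_\nu(x)$ is generated by a normal element, namely a monomial.

\begin{definition}
Two quantum charts are \emph{compatible} if they have the same canonical lifts $A_\nu$ and the same ideals $I_\nu$.
\end{definition}

The following result is the core of Theorem A.

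\begin{theorem}\label{main}
Every chart $X'$ of $K$ lifts to a unique quantum chart $x'$ compatible with $x$. It satisfies $\FF_q(x')=\FF_q(x)$.
\end{theorem}

\subsection{Models}
A \emph{model} is a normal projective variety with function field $K$ whose prime divisors are all toric or symplectic. It is a Poisson variety. If $D$ denotes the sum of its toric divisors, then $\operatorname{div}\omega=-D$.

A \emph{standard model} $S$ for $X$ is obtained as follows. Choose finitely many pairs $(v,a)$, and an integer $J=J(v,a)\geq1$ for each. Take a smooth projective toric variety for $T$ that contains these $D_v$ as disjoint divisors, and on which the corresponding $y$ are morphisms to $\PP^1$. For each pair, blow up $D_v\cap\{y=a\}$, then the same subvariety of the strict transform of $D_v$, and so on, $J$ times in all.

The exceptional divisors are $E_j=E(v,a,j)$ for $1\leq j\leq J$, and $(S,D)$ is log smooth. The chain $E_1,\dots,E_J$ is covered by coordinate patches. Their coordinates are monomials $X^m$ with $m\in v^\perp$, together with
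\begin{equation}\label{patch}
(t/u^j,\ u^{j+1}/t)\quad\text{for }0\leq j<J,\qquad\text{or}\qquad(t/u^J,\ u).
\end{equation}
By Lemma \ref{divisors}, any finite set of toric and symplectic divisors appears on a standard model. Its fan can be chosen to refine any given complete fan.

\section{Flat systems of lifts}

\subsection{The obstruction to flatness}
A \emph{system} $A$ on a model $Y$ is a family of lifts $A_\nu$, indexed by the prime divisors of $Y$, such that modulo each $\h^k$ almost all $A_\nu$ equal $\OO_\nu[[\h]]$. A \emph{line bundle} over $A$ is a family $L_\nu=g_\nu A_\nu$, where $g_\nu\in K_\h^\times$ and almost all $g_\nu$ are $1$. It reduces to a divisorial sheaf $\OO(\Theta)$. Its \emph{left order} is the system $g_\nu A_\nu g_\nu^{-1}$.

Let $L^{(k)}$ be the sheaf whose sections over $V$ are the elements of $K_\h/\h^k$ that lie in $L_\nu/\h^k$ for all $\nu$ meeting $V$. Put
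\[
\HH(\Theta)=\operatorname{coker}\Big(K\to\bigoplus_\nu K/\OO(\Theta)_\nu\Big),\qquad\HH=\HH(0).
\]
Lift a section of $L^{(k)}$ arbitrarily to $K_\h/\h^{k+1}$, and record for each $\nu$ its failure to lie in $L_\nu$. This gives an exact sequence of sheaves
\begin{equation}\label{seq}
0\to\OO(\Theta)\to L^{(k+1)}\to L^{(k)}\to\HH(\Theta).
\end{equation}
We say that $L$ is \emph{flat} at a point if the last map vanishes there for all $k$. This includes the case $L=A$.

If $\OO(\Theta)$ is Cohen--Macaulay, its Cousin complex is a flasque resolution \cite[Ch.~IV]{Ha}. Then
\begin{equation}\label{cousin}
\HH(\Theta)=\ker\Big(\bigoplus_{\operatorname{codim}p=2}H^2_p(\OO(\Theta))\xrightarrow{\ \partial\ }\bigoplus_{\operatorname{codim}p=3}H^3_p(\OO(\Theta))\Big).
\end{equation}
The operators $\{f,\cdot\}$ act on the Cousin complex of $\OO$. We call a class \emph{invariant} if all of them kill it. A \emph{Poisson derivation} with values in one of these modules is a derivation $\delta$ with $\delta\{f,g\}=\{\delta f,g\}+\{f,\delta g\}$. It is \emph{inner} if $\delta=\{h,\cdot\}$ for some $h$ in the module.

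\begin{lemma}\label{obstruction}\hfill
\begin{enumerate}
\item Suppose that $A$ is not flat, and let $k$ be minimal such that $A^{(k)}\to\HH$ is nonzero. Then this map factors through a Poisson derivation $\delta:\OO\to\HH$.
\item Let $A,A'$ be systems that agree modulo $\h^k$. Lift $f\in\OO_\nu$ to $b\in A_\nu$ and $b'\in A'_\nu$ with $b'-b\in\h^kK_\h$, and let $\delta_\nu f\in K/\OO_\nu$ be the class of $\h^{-k}(b'-b)$. Then $\delta_\nu$ is a Poisson derivation, and it vanishes exactly when $A_\nu$ and $A'_\nu$ agree modulo $\h^{k+1}$.
\item If both systems in (2) are flat at $p$ and $f\in\OO_p$, then the family $(\delta_\nu f)$ has class $0$ in $\HH_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
By minimality, $A^{(k)}\to\OO$ is surjective and its kernel $\h A^{(k-1)}$ lifts to $A^{(k+1)}$. So $\delta$ is defined. The Leibniz rules in (1) and (2) follow by applying the definitions to $bb_1$ and $\h^{-1}[b,b_1]$. Indeed, adding $\h^k\beta$ to $b$ and $\h^k\beta_1$ to $b_1$ changes $\h^{-1}[b,b_1]$ by $\h^k(\{\beta,b_1\}+\{b,\beta_1\})$ modulo $\h^{k+1}$. In (3), flatness lets us use the same $b$ and $b'$ modulo $\h^{k+1}$ for all $\nu$ through $p$.
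\end{proof}

\subsection{Flatness on standard models}
\begin{lemma}\label{standard}
Let $S$ be a standard model for $X$.
\begin{enumerate}
\item The canonical system $A(x)$ is flat on $S$.
\item Let $\Theta$ be supported on $D$ and the exceptional divisors. There is a flat line bundle $L(\Theta)$ over $A(x)$ that reduces to $\OO(\Theta)$ and has a flat left order. For toric $\nu$, the module $L(\Theta)_\nu$ is a power of $I_\nu(x)$.
\item The $\C[[\h]]$-module $\bigcap_\nu L(\Theta)_\nu$ is spanned by elements of $\TT_q(\Lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) At a point $p$ outside the exceptional divisors, $\OO_p[[\h]]$ lies in all $A_\nu$ through $p$. Otherwise, the coordinates $t/u^j$ and $u^{j+1}/t$ of \eqref{patch} lift to $\mu^j(t)$ and $\mu^{j+1}(t^{-1})$, and the other coordinates lift to themselves. The lifts lie in $A_{E_j}$ and $A_{E_{j+1}}$, because $\mu^{-1}(t)$ and $\mu(t^{-1})$ are in $\TT_q(\Lambda)$. They lie in the other $A_\nu$ through $p$, because $u$ is a unit there.

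(2) For a prime divisor $\nu$ of $T$ put $L_\nu=A_\nu$. For toric $\nu$ take the appropriate power of $I_\nu$. Along a chain put $L_{E_j}=g_jA_{E_j}$, where $g_0=1$ and $g_{j+1}=g_j\,\mu^j(t)^{e_j}$. Since $t/u^j$ vanishes to first order on $E_{j+1}$, there is a unique choice of the integers $e_j$ for which $L$ reduces to $\OO(\Theta)$.

The element $\mu^j(t)$ is a unit of $A_{E_j}$. So near any point of the chain, a single $g_j$ generates $L_\nu$ for all nontoric $\nu$. Multiply it on the right by powers of the lifted coordinates that define the components of $D$. The result generates all $L_\nu$ through that point. Thus $L$ and its left order are flat by (1).

(3) The conditions at the divisors of $T$ and $D$ say that a section $s$ is a Laurent polynomial over $\C[[\h]]$ with support in a fixed polytope. Write
\[
\mu^{-j}(g_j^{-1}s)=\sum_{m\in M/\Z c}x^m\,P_m(y)/Q(y),
\]
where $Q$ is a fixed product of factors $1-q^{i/2}y/a$. By division with remainder, the condition at $E_j$ says that $Q$ divides every $P_m$. These are linear equations over $\C[q^{\pm1/2}]$ in the coefficients of $s$, and $\C[[\h]]$ is flat over this ring.
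\end{proof}

\section{Flatness and flips}

\subsection{A sequence of flips}
By a \emph{stratum} of a dlt pair we mean the generic point of a log canonical center. The pair is log smooth at each stratum.

\begin{proposition}\label{mmp}
Let $Y$ be a smooth model. There are a standard model $S$, flips
\[
S=S_0\dashrightarrow S_1\dashrightarrow\dots\dashrightarrow S_n,
\]
and a birational morphism $\pi:S_n\to Y$. Each $(S_i,D)$ is $\Q$-factorial and dlt. The base of each flip has rational singularities, and no flipping or flipped locus contains a stratum.
\end{proposition}
\begin{proof}
Embed $Y$ by a space of Laurent polynomials in $X$. Choose $S$ so that it contains all prime divisors of $Y$, and so that its fan refines the normal fan of the convex hull of their supports. Then the induced movable linear system on $S$ has no base point at a zero-dimensional stratum. Its general member $\Theta$ therefore contains no stratum, and $(S,D+\eta\Theta)$ is dlt for a small rational $\eta>0$.

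We have $K_S+D+\eta\Theta\sim_\Q\eta\Theta$. The map $S\dashrightarrow Y$ extracts no divisor, and $\Theta$ becomes ample on $Y$. The contracted divisors have the same discrepancies on both sides, since $\Theta$ is general and $\operatorname{div}\omega=-D$ on both models. So $Y$ is a weak log canonical model of the pair. By \cite[Corollary 3.7 and Theorem 4.1]{Bi}, if a $\Q$-factorial dlt pair has such a model, then its minimal model program with scaling of an ample divisor terminates. All steps are flips, since $\Theta$ is movable. The last model maps to the ample model $Y$.

Flipping loci lie in the transform of $\Theta$. Discrepancies increase strictly over flipped loci \cite[Lemma 3.38]{KM}. By induction, neither locus contains a stratum. The base of a flip has rational singularities by relative Kawamata--Viehweg vanishing.
\end{proof}

The $S_i$ have rational singularities, and their divisorial sheaves are Cohen--Macaulay \cite[Theorem 5.22 and Corollary 5.25]{KM}. The divisor $K_{S_i}+D$ is Cartier, so $S_i\setminus D$ has canonical Gorenstein singularities.

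\begin{lemma}\label{smooth}
Each $S_i$ is smooth in codimension two.
\end{lemma}
\begin{proof}
Let $p$ have codimension two and not be a stratum. If $p\in D$, it is a cyclic quotient singularity of some order $r$, and the different has coefficient $1-1/r$ at $p$ \cite[Ch.~3]{Kol}. Since $K_{S_i}+D$ is Cartier, $r=1$.

Suppose that $p\notin D$ is singular. It is then a Du Val singularity. An exceptional divisor of its minimal resolution is symplectic and does not appear on $S$. So it equals $E(v,a,j_0)$ with $j_0>J$, where $J=0$ if $(v,a)$ was not used for $S$. Take a log resolution $R$ of $\operatorname{div}t\cup\operatorname{div}u$ over $\operatorname{Spec}\OO_p$. The forms $\Omega$ and $\omega$ are regular on $R$.

Complete $y,t$ to a basis of monomials by $X_3,\dots,X_N$ with exponents in $v^\perp$. Then $\omega/u$ is the toric volume form of the coordinates $1-a/y,\,t,\,X_3,\dots,X_N$. Let $\nu$ be a polar divisor of $\omega/u$ on $R$. It is monomial in these coordinates, and $\nu(u)>0$. As $\Omega$ has no residue along $\nu$, we get $\nu(X_i)=0$ for $i\geq3$. Call $\nu(t)/\nu(u)$ the slope of $\nu$. If $\nu$ is not exceptional, then $\nu(u)=1$ and $\nu$ is a divisor of $S$, so its slope is at most $J$.

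Take $\nu$ of maximal slope. This slope is at least $j_0$, so $\nu$ is exceptional. Its function field is generated by $X_3,\dots,X_N$ and $s=t^{\nu(u)}/u^{\nu(t)}$. The restriction of $\Omega$ to $\nu$ is a nondegenerate form in $\dlog X_3,\dots,\dlog X_N$. The fibers of $\nu$ over $p$ are complete rational curves, so they are tangent to the kernel of this regular $2$-form. Hence $s$ is a coordinate on them, and $\{s=0\}$ is a divisor of $\nu$ lying over $p$. The residue of $\omega/u$ along $\nu$ has a pole there, so a second polar divisor $\nu'$ passes through it. Since $s$ vanishes there, $\nu'(s)>0$. Thus $\nu'$ has a larger slope, a contradiction.
\end{proof}

\subsection{Poisson derivations into local cohomology}
\begin{lemma}\label{local}
Let $p\in S_i$ be a point of codimension $r\in\{2,3\}$ that is not a stratum.
\begin{enumerate}
\item $H^r_p(\OO)$ contains no nonzero invariant class.
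\item If $r=2$, every Poisson derivation $\delta:\OO_p\to H^2_p(\OO)$ is inner.
\end{enumerate}
\end{lemma}
\begin{proof}
The annihilator of a nonzero invariant class is a Poisson ideal with radical $\mathfrak m_p$. So (1) holds whenever $\mathfrak m_p$ is not a Poisson ideal.

\emph{Case 1: $p\notin D$.} The variety $S_i\setminus D$ has rational Gorenstein singularities and a symplectic form on its smooth locus. Hence it has symplectic singularities \cite{Na1}, and its irreducible Poisson subvarieties have even dimension \cite{Ka}. This proves (1) for $r=3$.

For $r=2$, the point $p$ is smooth and symplectic by Lemma \ref{smooth}, so (1) holds again. Using $\Omega$, we view $\delta$ as a closed $1$-form in the de Rham complex of $H^2_p(\OO)$. That complex is quasi-isomorphic to the de Rham complex of the residue field of $p$, placed in degrees $\geq2$. So the form is exact, which is (2).

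\emph{Case 2: $p\in D_v$ and $y|_{D_v}$ is a unit at $p$.} Lift this unit to $g\in\OO_p$ and put $\xi=d^{-1}g^{-1}\{g,\cdot\}$. For every $j\in\Z$, the derivation $\xi$ acts on $\OO(-jD_v)/\OO(-(j+1)D_v)$ as multiplication by $j$. It suffices to check this at the generic point of $D_v$, where it follows from $\{y,X^m\}=d\langle v,m\rangle yX^m$.

As $D_v$ is $\Q$-Cartier, each class in $H^r_p(\OO)$ vanishes in $H^r_p(\OO(eD_v))$ for some $e$. It then comes from $H_p^{r-1}(\OO(eD_v)/\OO)$, so it is killed by $(\xi+1)\cdots(\xi+e)$. Thus $\xi$ acts locally finitely on $H^r_p(\OO)$ with negative eigenvalues. This gives (1).

Since $\xi$ is bijective on $H^2_p(\OO)$, we may subtract an inner derivation from $\delta$ and assume that $\delta g=0$. Then $\delta$ commutes with $\xi$. The image of $\delta$ lies in a module of finite length, so $\delta$ factors through some $\OO/\OO(-eD_v)$. There $\xi$ has nonnegative eigenvalues. Hence $\delta=0$.

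\emph{Case 3: $p\in D_v$ and $y|_{D_v}$ is not a unit at $p$.} The residue of $\Omega$ along the normal variety $D_v$ is a multiple of $\dlog y$. By Lemma \ref{smooth}, it has poles only where $D_v$ meets other components of $D$. So $r=3$, and $p$ is a divisor on a component $Z$ of some $D_v\cap D_w$ along which the double residue $\rho$ of $\Omega$ is nonzero.

The subvariety $Z$ is normal and Poisson. By Jacobi's identity for complementary Pfaffians, the Pfaffian of its bracket is a nonzero constant times $\rho\,(\operatorname{Res}_Z\omega)^{-1}$. By adjunction for dlt pairs \cite[Sect.~4.2]{Kol}, the divisor $-\operatorname{div}\operatorname{Res}_Z\omega$ has coefficient in $[0,1)$ at $p$. This coefficient is an integer, so it is $0$. Thus $Z$ is symplectic at $p$, and $\mathfrak m_p$ is not a Poisson ideal.
\end{proof}

\subsection{The flatness theorem}
The $S_i$ all have the same prime divisors, so they carry the same systems.

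\begin{theorem}\label{flat}
In the setting of Proposition \ref{mmp}, the following hold:
\begin{enumerate}
\item A system that is flat on $S$ is flat on $S_n$ and on $Y$. In particular, $A(x)$ is flat on every smooth model.
\item The line bundles $L(\Theta)$ of Lemma \ref{standard} are flat on $S_n$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Suppose that $A$ is flat on $S_i$ but not on $S_{i+1}$. Let $f:S_{i+1}\to B$ be the flipped contraction and $Z$ its exceptional locus. The derivation $\delta$ of Lemma \ref{obstruction}(1) is supported on $Z$.

By Lemma \ref{local}(2), at each of the finitely many codimension two points $p\in Z$ we have $\delta=\{h_p,\cdot\}$ with $h_p\in H^2_p(\OO)$. Put $h=\sum h_p$. Since $\partial\circ\delta=0$ by \eqref{cousin}, every component of $\partial h$ is invariant. By Lemma \ref{local}(1), $\partial h=0$. So $h$ is an element of
\[
\Gamma_Z(S_{i+1},\HH)=H^2_Z(S_{i+1},\OO)=H^2_{f(Z)}(B,\OO_B),
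\]
where we used $Rf_*\OO=\OO_B$. The last group is zero, because $B$ is Cohen--Macaulay and $f(Z)$ has codimension at least three. Hence $\delta=0$, a contradiction.

So $A$ is flat on $S_n$. Since $\pi_*\OO=\OO_Y$ and $R^1\pi_*\OO=0$, the sequences \eqref{seq} show that local functions on $Y$ lift to every order. Thus $A$ is flat on $Y$.

(2) By \eqref{cousin}, it suffices to prove that $L=L(\Theta)$ is flat at each point $p$ of codimension two. At a stratum, $S_n$ agrees with $S$, so assume that $p$ is not one. We construct, by induction on $k$, an element $s\in K_\h^\times$ that generates all $L_\nu$ through $p$ modulo $\h^k$. For $k=1$ it exists because $p$ is smooth.

Given $s$, write $s^{-1}L_\nu=(1+\h^kh_\nu)A_\nu$. The $h_\nu$ define a class $h\in\HH_p=H^2_p(\OO)$. The system
\[
(1+\h^kh_\nu)A_\nu(1+\h^kh_\nu)^{-1}
\]
is the conjugate by $s$ of the left order of $L$, so it is flat at $p$ by (1). It agrees with $A$ modulo $\h^{k+1}$, with $\delta_\nu=\{h_\nu,\cdot\}$. By Lemma \ref{obstruction}(3) the class $h$ is invariant, so $h=0$ by Lemma \ref{local}. Hence $s$ can be corrected to a generator modulo $\h^{k+1}$.
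\end{proof}

\section{Quantization of a chart}
Fix a chart $X'$. In this section $A_\nu$ and $I_\nu$ refer to $x$.

\subsection{Formal quantization}
Choose a smooth $N$-dimensional cone in $M^*\otimes\mathbb R$, and let $o$ be the origin of its affine toric variety. If the cone is small enough and suitably placed, then every prime divisor of $T$ through $o$ is a divisor of $T'$, and
\begin{equation}\label{leading}
X'^m\in b(m)X^{\lambda m}(1+\mathfrak m_o),\qquad b(m)\in\C^\times,
\end{equation}
for a linear map $\lambda:M'\to M$. Comparing lowest terms of brackets shows that $\lambda$ is an isometry, hence injective. A generic real point of the cone defines a valuation of $K$ with value group $M$. It takes distinct values on the $X'^m$, so its value group is also $\lambda M'$. Thus $\lambda$ is bijective.

\begin{proposition}\label{formal}
There is a quantum chart $x'$ lifting $X'$ with the following properties:
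\begin{enumerate}
\item $A_\nu(x')=A_\nu$ if $\nu$ is toric or a divisor of $T'$, and $I_\nu(x')=I_\nu$ if $\nu$ is toric.
\item $x'^m\in b(m)x^{\lambda m}(1+\mathfrak m_o[[\h]])$.
\item $x'^m\in K[[\h^2]]$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Y$ be a smooth projective toric variety for $T'$. We look for a lift $x'^m$ of $X'^m$ such that
\begin{equation}\label{cond}
x'^mA_\nu=\begin{cases}A_\nu,&\text{if $\nu$ is a divisor of $T'$},\\ I_\nu^{\nu(X'^m)},&\text{if $\nu$ is a toric divisor of $Y$}.\end{cases}
\end{equation}
The ratio of two solutions lies in $A_\nu$ for all divisors of $Y$. By induction on the order in $\h$, it lies in $\C[[\h]]$.

Apply Proposition \ref{mmp} to $Y$. Let $H$ be a toric divisor of $Y$ and $\widetilde H$ its transform on $S_n$. Since $H$ is normal, $\pi_*\OO_{\widetilde H}=\OO_H$. Together with $R^1\pi_*\OO=0$, this gives
\begin{equation}\label{R1}
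\pi_*\OO(-\widetilde H)=\OO(-H),\qquad R^1\pi_*\OO(-\widetilde H)=0.
\end{equation}
The line bundle $L(-\widetilde H)$ equals $I_H$ at $H$ and $A_\nu$ elsewhere. It is flat on $S_n$ by Theorem \ref{flat}, and hence on $Y$ by \eqref{R1}. So, to any order, local equations of the toric divisors of $Y$ lift to local generators of these line bundles.

Products of powers of these lifts locally generate the line bundle on the right side of \eqref{cond}, which is therefore flat on $Y$. It reduces to $X'^m\OO_Y$, and $H^1(Y,\OO_Y)=0$. By \eqref{seq}, a solution $x'^m$ exists.

Any two choices of $Y$ are dominated by a third. So the solution is independent of $Y$ up to a scalar, and \eqref{cond} holds for all toric $\nu$. The conditions at the divisors through $o$ give $x'^m\in x^{\lambda m}\OO_o[[\h]]$. We fix the scalar by requiring (2). Uniqueness now yields the product formula of a quantum chart, and (1) follows from \eqref{cond} and ($*$). Finally, $\h\mapsto-\h$ is an anti-automorphism of $K_\h$ that preserves all $A_\nu$ and $I_\nu$. By uniqueness it fixes $x'^m$.
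\end{proof}

\subsection{Rationality}
\begin{proposition}\label{rational}
This quantum chart satisfies $\FF_q(x')\subseteq\FF_q(x)$.
\end{proposition}
\begin{proof}
Take $Y=\PP^N$, with affine coordinates $X'_1,\dots,X'_N$ and coordinate hyperplanes $H_0,\dots,H_N$. Since $\operatorname{Pic}T=0$, we can write $\pi^*\OO(1)=\OO(\Theta)$ with $\Theta$ as in Lemma \ref{standard}. By \eqref{R1}, the sheaf $\OO(\Theta-\widetilde H_i)$ on $S_n$ has $h^0=1$ and $h^1=0$.

By Theorem \ref{flat}(2), the global sections of $L(\Theta-\widetilde H_i)$ form a free $\C[[\h]]$-module of rank one, and a generator reduces to the $i$-th homogeneous coordinate. Global sections depend only on the set of prime divisors, so they can be computed on $S$. By Lemma \ref{standard}(3), there is a generator $s_i\in\TT_q(\Lambda)$.

The element $s_i$ generates $L(\Theta-\widetilde H_i)_\nu$ for every divisor $\nu$ of $\PP^N$. So $s_0^{-1}s_i$ satisfies \eqref{cond} on $\PP^N$, and $s_i=\beta s_0x'_i$ for some $\beta\in\C[[\h]]^\times$. Comparing lowest terms at $o$ by means of Proposition \ref{formal}(2) gives $\beta\in\C(q^{1/2})$.
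\end{proof}

\section{Comparison of canonical lifts}
It remains to compare $A_\nu(x)$ and $A_\nu(x')$ at the symplectic divisors outside $T'$. Suppose that they agree modulo $\h^k$. The derivation $\delta_\nu$ of Lemma \ref{obstruction}(2) is a closed $1$-form in the de Rham complex of $K/\OO_\nu$. The first cohomology of this complex is spanned by $\dlog\varpi$, where $\varpi$ is a uniformizer. Hence
\begin{equation}\label{residue}
\delta_\nu=\{h_\nu+r_\nu\log\varpi,\cdot\},\qquad h_\nu\in K/\OO_\nu,\quad r_\nu\in\C.
\end{equation}
We first show that $r_\nu=0$.

\subsection{A monodromy invariant}
Let $x,x'$ be any two quantum charts. We work modulo an arbitrary power of $\h$, on a Zariski open set $V\subseteq T\cap T'$ where all data are regular. The product extends to holomorphic functions on the universal cover of $V$. There we have logarithms $z(m)$ of $x^m$, linear in $m$, with $[z(m),z(n)]=\h\Lambda(m,n)$.

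An \emph{Euler derivation} of $x$ is a derivation $\EE$ with $\EE\h=\h$ that sends each $z(m)$ to an affine combination of the $z(n)$ with complex coefficients. One example is given by $\EE z(m)=z(m)/2$. For $g\in\pi_1(V)$ we have
\[
g\EE g^{-1}-\EE=\h^{-1}\ad l_g,
\]
where $l_g$ is a complex linear combination of the $z(m)$, additive in $g$. Let $\EE'$ and $l'_g$ be the same objects for $x'$. Since $\EE-\EE'$ kills $\h$, it equals $\h^{-1}\ad F$ for a holomorphic series $F$ on the universal cover. The element
\[
gF-F-l_g+l'_g
\]
is central. Denote its class in $\C[[\h]]/\C$ by $\kappa(x,x')(g)$.

Deck transformations change $l_g$ and $l'_g$ by complex constants, so $\kappa(x,x')$ is a homomorphism on $\pi_1(V)$. Another choice of $\EE$ adds to $F$ a symmetrized polynomial of degree at most two in the $z(m)$, with complex coefficients. This does not change $\kappa$. Clearly
\[
\kappa(x,x'')=\kappa(x,x')+\kappa(x',x'').
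\]

\begin{lemma}\label{kappa}\hfill
\begin{enumerate}
\item If $x'=\mu(x)$ is a quantum mutation of $x$, then $\kappa(x,x')=0$.
\item Let $\nu$ be symplectic, and suppose that $A_\nu(x)$ and $A_\nu(x')$ agree modulo $\h^k$. For a small loop $g$ around $\nu$,
\[
\kappa(x,x')(g)\equiv2\pi i\,(k-1)\,r_\nu\h^k\pmod{\h^{k+1}}.
\]
\item For the quantum chart of Proposition \ref{formal}, $\kappa(x,x')=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Use the coordinates $z_1=\log t$ and $z_2=\log y$, and linear coordinates that commute with both. The mutation changes only $z_1$, namely $z'_1=z_1+d\,\partial G/\partial z_2$. Choose $\EE$ with $\EE z_1=z_1$ and $\EE z_2=0$, acting by $1/2$ on the other coordinates. Choose $\EE'$ in the same way. Then $F=(\h\partial_\h-1)G$. By \eqref{G}, its terms of positive order in $\h$ are single-valued. The elements $l_g$ and $l'_g$ do not involve $z_1$ or $z_1'$, so they have no terms of positive order.

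(2) By (1), we may mutate both charts and assume that $\nu$ lies in both tori. Then $l_g=l'_g=0$. Put $H=h_\nu+r_\nu\log\varpi$, with $h_\nu$ lifted to $K$. Modulo $\h^{k+1}$, the quantum chart $x''=\exp(-\h^{k-1}\ad H)(x')$ lies in $A_\nu(x)$. So, to this order, $\EE-\EE''=\h^{-1}\ad F''$ with $F''$ holomorphic near a general point of $\nu$. Conjugating back gives
\[
F\equiv F''+\h^k\big((k-1)H+\EE''H\big)\pmod{\h^{k+1}}.
\]
Modulo $\h$, the term $\EE''H$ is a holomorphic vector field applied to $H$, so it is single-valued. The formula follows.

(3) By (2) and Proposition \ref{formal}(1), $\kappa$ vanishes on small loops around all divisors of $T'$. So it factors through $\pi_1(T')$. Since $\lambda$ is bijective, this group is generated by circle orbits of $T$ near $o$.

By Proposition \ref{formal}(2), $z'(m)$ is the sum of $z(\lambda m)$, a complex constant, and a series that vanishes at $o$. Choose $\EE$ and $\EE'$ to correspond under this affine change of coordinates. Then $(\EE-\EE')z(m)$ is a polynomial in the $\log X_i$ whose coefficients vanish at $o$. The same is therefore true of $X_i\partial F/\partial X_i$. Now shrink the circle toward $o$ by scaling all coordinates equally. Then $gF-F$ tends to $0$, and $l_g-l'_g$ tends to a complex constant. So $\kappa(x,x')(g)=0$.
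\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $x'$ be as in Proposition \ref{formal}. We show by induction on $k$ that $A_\nu(x)$ and $A_\nu(x')$ agree modulo $\h^k$ for all symplectic $\nu$. Both charts and their mutations are even in $\h$. So modulo $\h^2$ both lifts equal $\OO_\nu\oplus\h\OO_\nu$, and the claim holds for $k=2$.

Assume it for some $k\geq2$. By Lemma \ref{kappa}(2) and (3), $r_\nu=0$ in \eqref{residue}. Let $Y$ be any standard model for $X'$. The system $A(x')$ is flat on $Y$ by Lemma \ref{standard}, and $A(x)$ is flat on $Y$ by Theorem \ref{flat}. By Proposition \ref{formal}(1), we can take $h_\nu=0$ unless $\nu$ is an exceptional divisor of $Y$. These divisors contain no stratum.

At a point $p$ of codimension two, the class of $(h_\nu)$ in $H^2_p(\OO)$ is invariant by Lemma \ref{obstruction}(3). So it is zero, by Lemma \ref{local} applied to the standard model $Y$. Since $H^1(Y,\OO)=0$, the $h_\nu$ are the polar parts of a single rational function. This function has no poles on the toric variety underlying $Y$, so it is constant. Hence all $\delta_\nu$ vanish. Every symplectic divisor appears on some $Y$, so the induction is complete and $x'$ is compatible with $x$.

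Any compatible lift of $X'$ satisfies \eqref{cond}. It therefore has the form $\chi(m)x'^m$ for a character $\chi:M'\to1+\h\C[[\h]]$. Suppose that $\chi\neq1$. To leading order, this rescaling is $\exp(\h^{k-1}\ad\log X'^n)$ for some $k\geq1$ and some nonzero $n\in M'\otimes\C$. It changes the canonical lift at the divisor $E(v,a,1)$ of the chart $X'$, with $r_\nu=\langle v,n\rangle$. This is nonzero for a suitable $v$, which proves uniqueness.

Finally, $x$ is the unique lift of $X$ compatible with $x'$. So Proposition \ref{rational} applies in both directions, and $\FF_q(x')=\FF_q(x)$.\qed

\subsection{Proof of Theorem A}\label{proofA}
First let $\kk=\C$ and let $\Lambda$ be nondegenerate. View $\varphi$ as a chart, and let $\varphi_q$ send the monomials of $\FF_q(\Lambda')$ to its compatible lift $x'$. This is an isomorphism by Theorem \ref{main}, and (1) is clear. Compatibility is transitive, so uniqueness gives (2).

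In each case of (3), the stated formula satisfies \eqref{cond} and has lowest coefficients independent of $\h$. It is therefore the chart of Proposition \ref{formal}. This also covers the mutations of \cite{BZ}. Each of them is a monomial map composed with the mutations at $(v,a)$, where $v$ is fixed and $a$ runs over the roots of a binomial $1+y^e$.

Next let $\kk$ be arbitrary. The map $\varphi$ is defined over a finitely generated subfield $\kk_1$, which we embed in $\C$. The definition of compatibility is algebraic, so by uniqueness $\varphi_q$ commutes with $\operatorname{Aut}(\C/\kk_1)$. The pairs $(s,s')$ of quantum Laurent polynomials with $sx'^m=s'$ thus form a stable subspace. It is defined over $\kk_1(q^{1/2})$, and hence so is $x'^m$. The same applies to $\varphi^{-1}$. Any two embeddings of $\kk_1$ are conjugate, so the result does not depend on the embedding.

If $\Lambda$ is degenerate, write $M=\ker\Lambda\oplus M_1$. The Poisson center of $K(\Lambda)$ is $\kk(\ker\Lambda)$, and $\varphi$ identifies the two Poisson centers. Apply the nondegenerate case to $M_1$ over this field. A change of the complement $M_1$ is a translation over this field, so by (3) it does not affect $\varphi_q$.\qed

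\section{Upper quantum cluster algebras}
By Theorem A(3), the quantum seeds of $\UU_q$ are mutually compatible quantum charts. To each seed are attached a mixed Laurent ring and a mixed quantum torus, in which the noninverted frozen variables have nonnegative exponents. The algebras $\UU$, $\UU_q$ and $\UU_\ep$ are the intersections of these rings over all seeds.

\subsection{Proof of Theorem B}
Since $\widetilde B$ has full rank, $\UU$ is a finite intersection of mixed Laurent rings by \cite[Corollary 1.9]{BFZ}. Here we also use that the order of vanishing along a frozen variable does not depend on the seed. So $\UU$ is a Krull domain. Each mixed Laurent ring is a localization of $\UU$. Hence the set $\mathcal V$ of valuations of the height one primes of $\UU$ is the set of all prime divisors of these rings.

Let $r\in\FF_q(x)\cap K_\h$. Then $r$ lies in the mixed quantum torus of a seed if and only if two conditions hold:
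\begin{enumerate}
\item[(i)] $r\in A_\nu$ for all prime divisors $\nu$ of the mixed Laurent ring;
\item[(ii)] for each toric $\nu$, the element $r$ lies in some integer power of $I_\nu$.
\end{enumerate}
Indeed, (i) says that the coefficients of the powers of $\h$ are mixed Laurent polynomials, and (ii) bounds their supports uniformly. A Laurent polynomial over $\C[[\h]]$ that lies in $\FF_q(x)$ has coefficients in $\C(q^{1/2})$, as one sees by clearing a denominator.

Thus $\UU_q$ is spanned over $\C(q^{1/2})$ by those $r$ that satisfy (ii) and lie in $A_\nu$ for all $\nu\in\mathcal V$. The map $\varphi$ matches $\mathcal V'$ with $\mathcal V$, and $\varphi_q$ matches the $A_\nu$ and the $I_\nu$. Hence $\varphi_q(\UU'_q)=\UU_q$.\qed

\subsection{Proof of Theorem C}
The $(q^{1/2}-\ep^{1/2})$-adic valuation of $\FF_q(x)$ is the same in all seeds, because the mutation formulas specialize. Denote its residue skew field by $\FF_\ep$. An element of $\UU_q$ whose coefficients in the initial seed are regular at $\ep^{1/2}$ therefore specializes to an element of $\UU_\ep$.

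Identify $K$ with the central subfield of $\FF_\ep$ generated by the $x^{\ell m}$. Then $\FF_\ep$ has dimension $\ell^N$ over $K$. On Laurent polynomials, its regular trace $\tr$ is $\ell^N$ times the projection to the exponents in $\ell M$. We use the result \cite[Theorem B(2)]{HLY} that
\begin{equation}\label{trace}
\tr(\UU_\ep)\subseteq\UU.
\end{equation}

(1) Let $X'^m\in\UU$, and let $\Pi$ be its Newton polytope in the initial seed. We claim:
\begin{itemize}
\item[($**$)] every nonzero $r\in\UU_\ep$ with $\Newt r\subseteq\Pi$ has $\Newt r=\Pi$.
\end{itemize}
The element $f=\tr(r^\ell)$ lies in $\UU$ by \eqref{trace}. As a Laurent polynomial in $X$, it has Newton polytope $\Newt r$. So $f/X'^m$ is regular on $T'$ and along all toric divisors. It is therefore a nonzero constant, which proves the claim.

If $\nu\in\mathcal V$, then $\nu(X'^m)\geq0$, and the definition of the canonical lifts gives $x'^m\in A_\nu(x')=A_\nu(x)$. Hence $x'^m\in\UU_q$, by the description above. By \eqref{cond}, its Newton polytope is $\Pi$. Its coefficient at the vertex $\lambda m$ is the constant $b(m)$.

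Suppose that some other coefficient had a pole at $\ep^{1/2}$. Clearing the pole and specializing would give a nonzero element of $\UU_\ep$ that is supported in $\Pi$ and misses a vertex. This contradicts ($**$). So $x'^m$ specializes to an element of $\UU_\ep$.

The element $(x'^m)^\ell-b(m)^{\ell-1}X'^m$ of $\UU_\ep$ is supported in $\ell\Pi$ and misses the vertex $\ell\lambda m$. By ($**$) for $X'^{\ell m}$, it is zero.

Since $\lambda$ is bijective, the $x'^m$ for $m$ in a set of representatives of $M'/\ell M'$ have lowest exponents in distinct cosets of $\ell M$. So they form a $K$-basis of $\FF_\ep$, and $\tr(x'^m)=0$ for $m\notin\ell M'$. The coordinates of $r\in\UU_\ep$ in this basis are $\ell^{-N}\tr(rx'^{-m})$. By \eqref{trace}, they lie in $\C[X_1'^{\pm1},\dots,X_N'^{\pm1}]$. Thus $\UU_\ep$ is contained in the quantum torus generated by the $x_i'^{\pm1}$, and (1) follows.

(2) The map $\varphi$ sends each cluster of $\UU'$ to a Laurent chart of $\UU$. By (1), $\varphi_q$ preserves the valuations at $\ep^{1/2}$ and induces an isomorphism $\varphi_\ep:\FF'_\ep\to\FF_\ep$. Moreover, each $r\in\UU_\ep$ is a Laurent polynomial in the image of each quantum cluster of $\UU'_\ep$.

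The Newton polytope of $r$ in such a cluster equals that of $\tr(r^\ell)\in\varphi(\UU')$ in the corresponding classical cluster. So the noninverted frozen variables occur in $r$ with nonnegative exponents. Hence $\UU_\ep\subseteq\varphi_\ep(\UU'_\ep)$. The opposite inclusion follows from $(\varphi^{-1})_q=\varphi_q^{-1}$.\qed

\end{document}
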